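\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\Za}{Z^{(1)}_t}
\newcommand{\Zb}{Z^{(2)}_t}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[A two islands theorem]{A two islands theorem for the parabolic Anderson model with arbitrary i.i.d.\ potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small {\bf Abstract:} We study the equation $\partial_tu=\Delta u+\xi u$ on $\Z^d$, started from a unit mass at the origin, for a non-constant i.i.d.\ potential $\xi$ with values in $[-\infty,\infty)$. For $d\ge2$ we assume only the G\"artner--Molchanov condition for the existence of a solution, and that $\{\xi>-\infty\}$ is supercritical. For $d=1$ we also need a moment of the negative part. We prove that, almost surely, two balls of radius $(\log t)^3$ carry asymptotically all the mass at all large times $t$, and that one ball does so with high probability. For tails heavier than double-exponential the balls can be replaced by single sites. This gives complete localisation and the two cities theorem in the whole single-peak class.}
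\end{quote}

\section{Introduction and main results}

\subsection{The parabolic Anderson model and the number of islands}
Let $(\xi(z)\colon z\in\Z^d)$ be independent and identically distributed. The \emph{parabolic Anderson model} is the problem
\begin{equation}\label{pam}
\partial_tu(t,z)=\Delta u(t,z)+\xi(z)u(t,z),\qquad u(0,z)=\mathbf 1_0(z),
\end{equation}
where $\Delta f(z)=\sum_{y\sim z}[f(y)-f(z)]$. Its solution is intermittent: at large times, most of the total mass $U(t)=\sum_zu(t,z)$ lies on a few small islands far from the origin. We refer to \cite{K16} for background. This paper determines how many islands are needed.

Sznitman \cite{S98}, for Poissonian obstacles, and G\"artner, K\"onig and Molchanov \cite{GKM07}, for double-exponential and heavier tails, bounded the number of islands by $t^{o(1)}$. K\"onig, M\"orters and Sidorova \cite{KMS06} proved that for Pareto potentials a single site carries the mass with high probability, which is called \emph{complete localisation}. With Lacoin they then proved the \emph{two cities theorem} \cite{KLMS09}: for the same potentials, two sites suffice almost surely. Finer asymptotics in this case have recently been obtained in \cite{S26}.

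For lighter tails the known results hold in probability. A single island was found for exponential potentials in \cite{LM12}, and complete localisation was proved for Weibull potentials in \cite{ST14,FM14}. Biskup, K\"onig and dos Santos \cite{BKS18} found a single island of bounded size for regular double-exponential tails. They expect an almost sure theorem with two islands, and they leave bounded and almost bounded potentials open. Ding and Xu \cite{DX19,DX20} found a single island for discrete-time walks among hard Bernoulli obstacles in $d\ge2$.

Each of these results uses the particular form of the distribution. To our knowledge, Pareto potentials are the only ones for which a bounded number of islands is known to suffice almost surely. We show that the number of islands does not depend on the distribution: it is one in probability and two almost surely.

\subsection{The parabolic Anderson model with arbitrary potential}
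We write $\Prob$ and $\langle\,\cdot\,\rangle$ for probability and expectation with respect to $\xi$, and $p_c$ for the critical probability of site percolation on $\Z^d$. Throughout, $\xi(0)$ takes values in $[-\infty,\infty)$, is not almost surely constant, and satisfies the following.
\begin{itemize}
\item[(A1)] $\big\langle\big(\xi_+(0)/\log(2+\xi_+(0))\big)^d\big\rangle<\infty$.
\item[(A2)] If $d\ge2$, then $\Prob(\xi(0)>-\infty)>p_c$. If $d=1$, then $\langle\xi_-(0)^\beta\rangle<\infty$ for some $\beta>0$.
\end{itemize}
By \cite[Theorem~2.1]{GM90}, under (A1) the problem \eqref{pam} has a unique nonnegative solution, $U(t)$ is finite, and
\[
u(t,z)=\E_0\Big[\exp\Big\{\int_0^t\xi(X_s)\dd s\Big\};\,X_t=z\Big],
\]
where $X$ is the random walk with generator $\Delta$. Condition (A1) is also essentially necessary for existence.

Let $\cI$ be the event that the origin lies in an infinite cluster of $\{\xi>-\infty\}$. It has probability one if $\xi$ is real-valued. We write $|\cdot|$ for the $\ell^1$-norm, $B(x,r)=\{z\in\Z^d\colon|z-x|\le r\}$ and $B(r)=B(0,r)$. For $A\subset\Z^d$ we put $u(t,A)=\sum_{z\in A}u(t,z)$.

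\begin{theorem}[Two islands]\label{thm1}
There are $\Z^d$-valued processes $\Za\neq\Zb$ such that, with $B^{(i)}_t=B(Z^{(i)}_t,(\log t)^3)$, the following hold under $\Prob(\,\cdot\,|\,\cI)$.
\begin{enumerate}
\item[(i)] $u(t,B_t^{(1)}\cup B_t^{(2)})/U(t)\to1$ almost surely as $t\to\infty$.
\item[(ii)] $u(t,B_t^{(1)})/U(t)\to1$ in probability as $t\to\infty$.
\item[(iii)] Almost surely, there are arbitrarily large times $t$ at which no ball of radius $(\log t)^3$ carries more than half of $U(t)$.
\end{enumerate}
\end{theorem}

The second theorem reduces the islands to single sites. Let $\varphi(v)=-\log\Prob(\xi(0)>v)$.
\begin{itemize}
\item[(A3)] $\xi(0)$ is unbounded above, and $\displaystyle\limsup_{v\to\infty}\frac{\varphi(v+K)}{\varphi(v)}<2$ for every $K>0$.
\end{itemize}

\begin{theorem}[Two cities and complete localisation]\label{thm2}
If (A3) also holds then, under $\Prob(\,\cdot\,|\,\cI)$, as $t\to\infty$,
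\[
\frac{u(t,\Za)+u(t,\Zb)}{U(t)}\to1\ \text{ almost surely},\qquad\frac{u(t,\Za)}{U(t)}\to1\ \text{ in probability}.
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm2} covers Pareto, log-normal, Weibull, Gaussian and Poisson potentials, and the tails $\varphi(v)=\exp(v^\gamma)$ with $0<\gamma<1$. For the latter, complete localisation was conjectured in \cite{FM14}. Theorem~\ref{thm1} covers, in addition, double-exponential, almost bounded and bounded potentials, hard traps, and distributions that belong to no universality class.
\end{remark}

\begin{remark}
In \cite[Remark~3]{KLMS09} it was predicted that complete localisation fails somewhere in the single-peak class of \cite{HKM06}. Under (A2) this is not so, because that class satisfies (A3).

Indeed, let $H(t)=\log\langle e^{t\xi(0)}\rangle$. In that class, by \cite[Proposition~1.1]{HKM06}, there is a continuous function $k$ with $k(t)/t\to\infty$ such that $(H(ty)-yH(t))/k(t)\to\widehat H(y)$ for $y>0$. The limit $\widehat H$ is smooth and strictly convex, with $\widehat H(1)=0<\widehat H'(1)$. By the G\"artner--Ellis theorem, $\varphi\big((H(t)+xk(t))/t\big)/k(t)$ converges, for $x$ near $\widehat H'(1)$, to a positive continuous function of $x$. Since $k(t)/t\to\infty$, this gives $\varphi(v+K)/\varphi(v)\to1$.
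\end{remark}

\begin{remark}
The constant $2$ in (A3) cannot be increased. Let $c>2$, and let $\xi(0)$ take values in $\{0,1,4,9,\dots\}$ with $\Prob(\xi(0)\ge k^2)=\exp(-c^k)$ for $k\ge1$. The upper limit in (A3) is then $c$. Define $t$ by $d\log t=(1+c/2)c^k$ and take $\delta>0$ small. With probability tending to one as $k\to\infty$, we have $\xi\le k^2$ on $B(t^{1+\delta})$, and $B(t^{1-\delta})$ contains two adjacent sites of value $k^2$.

Let $v$ solve \eqref{pam} with zero boundary condition outside $B(t^{1+\delta})$. As $\xi(z)=O(\log|z|)$, the Poisson tail of the number of jumps shows that $u(t,\cdot)-v(t,\cdot)$ has vanishing mass. Walks that reach the two sites in unit time and stay on them give $\log\|v(t)\|_2\ge t(k^2-2d+1-o(1))$. Since $s\mapsto\log\|v(s)\|_2$ is convex and vanishes at $0$, the Rayleigh quotient of $v(t)$ for $\Delta+\xi$ is at least $k^2-2d+1-o(1)$. Hence $\sum_z\sum_{y\sim z}v(t,y)v(t,z)\ge(1-o(1))\|v(t)\|_2^2$, which rules out complete localisation.
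\end{remark}

\begin{remark}
We do not claim that the exponent $3$ is optimal; for hard Bernoulli obstacles the radius has order $(\log t)^{1/d}$, see \cite{DX20}. We do not obtain limit laws for the islands, as several of the papers above do in their settings. In $d=1$ we do not treat lower tails heavier than (A2) allows. Very heavy lower tails are known to change the behaviour of that model \cite{BK01}.
\end{remark}

\subsection{Overview: How ties between islands are excluded}
We attach to each site $x$ a local growth rate $\zeta(x)$ and a cost $\Gamma(x)$ of travelling there from the origin. The cost is minus the logarithm of a Green's function at energy $\zeta(x)$. Walks that settle near $x$ contribute about $\exp\{t\zeta(x)-\Gamma(x)\}$ to $U(t)$. So three islands can share the mass only if three of the lines $t\mapsto t\zeta(x)-\Gamma(x)$ almost meet in one point.

The law of $\zeta(x)$ may have atoms, so it cannot be used to exclude this. We use the randomness of the \emph{position} of an island instead. This idea, the Green's function cost, and the selection of islands by quantiles are due to Ding and Xu \cite{DX19,DX20}. They approximate the cost by a norm. We avoid this step and show directly that the level sets of the cost are porous, and hence have small volume. The argument is modelled on the annular decay of doubling geodesic spaces \cite{CM98,T07}, and it is uniform in the energy.

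Section~\ref{sec2} studies the cost in a reduced potential, from which a sparse set of favourable cubes has been removed. It then compares the reduced and the true potential. Section~\ref{sec3} decomposes $u$ and proves the theorems. There the mass on an island is controlled by the time reversal argument of \cite{GKM07}, also used in \cite{KMS06}. The probability of a tie is bounded by resampling the competing islands.

\section{Preparations: The cost of reaching a site}\label{sec2}

Adding a constant to $\xi$ does not change $u/U$. We therefore assume that $\Prob(\xi(0)\le0)>0$ and $\Prob(\xi(0)\ge3a)>0$ for some $a\in(0,1)$. The positive constants $c,C$ depend only on $d$ and the law of $\xi(0)$, and may change from line to line. Paths are nearest-neighbour paths. For finite $D$, let $\lambda_1(D)$ be the principal Dirichlet eigenvalue of $\Delta+\xi$ in $D$. We put $\kappa=\kappa(\lambda)=\log(2+\lambda)$, and note that (A1) implies
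\begin{equation}\label{tail}
\Prob(\xi(0)\ge v)\le C(v^{-1}\log v)^d,\qquad v\ge2.
\end{equation}

\subsection{The reduced potential}
Everything in this section depends on a large integer $L$, which we suppress in the notation. Let $\theta=1/(8d^2)$ and
\begin{gather*}
j=\lceil L^\theta\rceil,\qquad\eta=\frac a{8dj^{d+1}},\qquad\ell=L^{5/2},\qquad R=e^{3L},\\
b=\sup\{v\colon\Prob(\xi(0)\ge v)\ge e^{-j}\},\qquad q=b-\eta.
\end{gather*}
Then $2a\le q\le Ce^{2j}$ and $1/\eta\le CL^{1/4}$.

Partition $\Z^d$ into cubes of side $j$. A cube, and each of its sites, is \emph{bad} if the maximum of $\xi$ on it exceeds $b$ or the minimum exceeds $0$. This has probability at most $j^de^{-j}+\Prob(\xi(0)>0)^{j^d}\le e^{-c_0j}$, for some $c_0>0$. Put
\[
S=e^{c_0j/(2d)},\qquad\eps=S^{-1/2}.
\]
Both $1/\eps$ and $\eps S$ grow faster than any power of $L$. The \emph{reduced potential} $\xi^\circ$ equals $\min\{\xi,0\}$ on bad sites and $\xi$ elsewhere.

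Let $\lambda\ge q$ and $V=(\lambda-\xi^\circ)_+$. Every cube $Q$ contains a site $y$ with $V(y)\ge a$. For $x\in Q$ we have $f(x)^2\le2f(y)^2+2dj\sum|\nabla f|^2$, where the sum is over the edges of $Q$. Summing over $x$ and $Q$ gives the first of the inequalities
\begin{equation}\label{form}
-\Delta+V\ge4\eta,\qquad\lambda-\xi^\circ\ge V-\eta,
\end{equation}
and the second holds because $\xi^\circ\le b$. Thus $\lambda-\Delta-\xi^\circ\ge3\eta$, and the Green's function
\[
G_\lambda(x,y)=\int_0^\infty\E_x\big[e^{\int_0^t(\xi^\circ(X_s)-\lambda)\dd s};\,X_t=y\big]\dd t=\sum_{\gamma\colon x\to y}\ \prod_i\frac1{2d+\lambda-\xi^\circ(\gamma_i)}
\]
is symmetric and at most $1/(3\eta)$. We call the product the \emph{weight} of the path $\gamma$. We have
\begin{equation}\label{tri}
G_\lambda(x,z)G_\lambda(z,y)\le L\,G_\lambda(x,y),\qquad G_\lambda(z,z)\le\frac L{1+\xi_-(z)}.
\end{equation}
Indeed, the paths through $z$ have total weight $G_\lambda(x,z)G_\lambda(z,y)/G_\lambda(z,z)$, and $(2d+\lambda-\xi^\circ(z))G_\lambda(z,z)=1+\sum_{y\sim z}G_\lambda(y,z)$. For $\lambda>\lambda_1(D)$ we write $G^D_\lambda$ for the Green's function of the \emph{true} potential in $D$. It has the same expansion, with $\xi$ in place of $\xi^\circ$ and paths in $D$.

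We shall cut paths at a finite set $A$ as follows. Let $z_1$ be the first site of $A$ on the path. Let $z_2$ be the first site of $A$ after the last visit to $z_1$, and so on. For either kind of Green's function $G$ this gives
\begin{equation}\label{cut}
G(x,y)\le\sum_{k\ge0}\ \sum_{\substack{z_1,\dots,z_k\in A\\ \text{distinct}}}\ \prod_{i=1}^kG(z_i,z_i)\prod_{i=0}^kP(z_i,z_{i+1}),\qquad z_0=x,\ z_{k+1}=y.
\end{equation}
Here $P(v,w)$ is the total weight of the paths from $v$ to $w$ without interior sites in $A$, where the factors of endpoints in $A$ are omitted.

Finally, the \emph{entry cost} $\chi(x)\in[0,\infty]$ is the minimum of $\sum_i\log(1+\xi_-(\gamma_i))$ over the paths $\gamma$ from $x$ to a site at distance $\lfloor\ell\rfloor$ from $x$. It depends only on the potential in $B(x,\ell)$.

\begin{lemma}[Typical potentials]\label{typ}
Let $\cC=\Z$ if $d=1$. If $d\ge2$, let $\cC$ be the infinite cluster of $\{\xi\ge-M\}$ for a sufficiently large constant $M$. The event $\Omega_L$ that the following hold has probability at least $1-e^{-cj}$.
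\begin{enumerate}
\item[(i)] $B(S)$ contains no bad site, and $B(x,S)$ contains at most $L^{5/4}$ bad sites for each $x\in B(3R)$.
\item[(ii)] $G_\lambda(x,y)\le\exp\{CL-c\kappa|x-y|\}$ for $x,y\in B(3R)$ and $q\le\lambda\le e^{L+1}$.
\item[(iii)] For $x\in B(4R)$, the ball $B(x,L^2)$ meets $\cC$. So does every path in $\{\xi>-\infty\}$ from $x$ to a site at distance $L^2$ from $x$.
\item[(iv)] Any $x,y\in\cC\cap B(4R)$ are joined by a path $\gamma$ with $\sum_i\log(2+\xi_-(\gamma_i))\le C|x-y|+L^C$. Moreover, $\chi(x)\le L^{3d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The probability that a given ball of radius $S$ meets $k$ bad cubes is at most $(Ce^{-c_0j/2})^k$. Use this with $k=1$ and $k=L$, and note that $Lj^d\le L^{5/4}$.

(ii) Let $\tau_y$ be the hitting time of $y$, and put
\[
E_\lambda(x,y)=\E_x\big[e^{-\int_0^{\tau_y}(\lambda-\xi(X_s))_+\dd s};\,\tau_y<\infty\big].
\]
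The walk visits at least $|x-y|$ distinct sites before $\tau_y$. Keeping only the first holding time at each of them gives
\[
\langle E_\lambda(x,y)\rangle\le\Big\langle\frac{2d}{2d+(\lambda-\xi(0))_+}\Big\rangle^{|x-y|}\le e^{-c\kappa|x-y|},\qquad\lambda\ge a.
\]
The last step uses $\Prob(\xi(0)\le0)>0$ for bounded $\lambda$, and \eqref{tail} for large $\lambda$. Apply Markov's inequality for $\lambda=2^ia$ and use monotonicity in $\lambda$. With probability at least $1-e^{-L}$, we get $E_\lambda(x,y)\le\exp\{CL-c\kappa|x-y|\}$ throughout the range in (ii).

By \eqref{form} we have $\xi^\circ-\lambda\le\frac12(2\eta-V)-\frac12V$. The Cauchy--Schwarz inequality and $V\ge(\lambda-\xi)_+$ now give
\[
G_\lambda(x,y)^2\le(-\Delta+V-2\eta)^{-1}(x,y)\,(-\Delta+V)^{-1}(x,y)\le\frac1{2\eta}\cdot\frac{E_\lambda(x,y)}{4\eta}.
\]

(iii), (iv) For $d=1$, (iii) is trivial. By (A2) and the exponential Chebyshev inequality, (iv) holds with the bound $C(|x-y|+L^2)$, outside an event of probability $e^{-L}$.

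For $d\ge2$ we use a standard renormalisation. Call $i\in\Z^d$ \emph{sound} if two conditions hold in $Q_i=ki+[-2k,2k]^d$. First, the set $\{\xi>-\infty\}\cap Q_i$ has exactly one component of $\ell^\infty$-diameter at least $k$, and this \emph{large component} joins all pairs of opposite faces. Second, $\xi\ge-M$ on that set. For supercritical site percolation, the probability of the first condition tends to one as $k\to\infty$, see \cite{PP96}.

Call a bond open if both its ends are sound. This process has a finite range of dependence. If $k$ and then $M$ are large, by \cite{LSS97} it dominates an independent bond percolation with parameter as close to one as we wish. Let $\mathcal S$ be the infinite cluster of the latter. The large components of adjacent sound cubes intersect, so those with index in $\mathcal S$ lie in $\cC$.

By Peierls' argument, outside an event of probability $e^{-L}$, every connected set of indices that meets $B(5R)$ and has diameter at least $L^{3/2}$ meets $\mathcal S$. In particular $B(x,L^2)$ meets $\cC$. A path as in (iii) visits $ki+[-k/2,k/2]^d$ for some $i\in\mathcal S$ and afterwards leaves $Q_i$. So it meets the large component of $Q_i$. This proves (iii). It also shows that each $x\in\cC\cap B(4R)$ is joined to such a component by a path in $\cC\cap B(x,L^2)$.

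By \cite[Theorem~1.1]{AP96}, in supercritical bond percolation the probability that $0$ and $i$ are connected, but not by a path of length at most $C|i|$, decays exponentially in $|i|$. Hence, outside an event of probability $e^{-L}$, any $i,i'\in\mathcal S\cap B(5R)$ are joined by an open path of length at most $C(|i-i'|+L^2)$. (If they are close, pass through a third index at distance of order $L^2$.) This gives the path in (iv). Finally, $\chi(x)\le|B(\ell)|\log(1+M)$ for $x\in\cC$.
\end{proof}

By the Borel--Cantelli lemma, $\Omega_L$ holds almost surely for all large $L$. On $\cI$, the origin is then joined to $\cC$ by a fixed path in $\{\xi>-\infty\}$. Therefore
\begin{equation}\label{origin}
\chi(0)\le L^{3d}\quad\text{for all large $L$, almost surely on $\cI$.}
\end{equation}

\subsection{The travel cost and its level sets}
In this subsection we work on $\Omega_L$ and assume $q\le\lambda\le e^{L+1}$. Let $\hat x$ be a site of $\cC$ nearest to $x$, chosen by a fixed rule, and put
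\[
g_\lambda(x,y)=-\log G_\lambda(\hat x,\hat y).
\]

\begin{lemma}[Travel cost]\label{cost}
Let $x,y,z\in B(2R)$.
\begin{enumerate}
\item[(i)] We have $c\kappa|x-y|-L^C\le g_\lambda(x,y)\le C\kappa|x-y|+L^C$ and $g_\lambda(x,z)\le g_\lambda(x,y)+g_\lambda(y,z)+L^C$.
\item[(ii)] We have $g_\lambda(x,y)-L^C\le-\log G_\lambda(x,y)\le\chi(x)+g_\lambda(x,y)+\chi(y)+L^C$. If $|x-y|\ge2\ell$, then the upper bound is an equality up to an error $L^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each factor in the weight of a path is at least $((2d+\lambda)(1+\xi_-))^{-1}$. So (i) follows from Lemma~\ref{typ}(ii), (iv) and \eqref{tri}.

For (ii) we claim that, for $x\in B(2R)$ and $y\in B(3R)$,
\begin{equation}\label{entry}
G_\lambda(x,y)\ge e^{-\chi(x)-L^C}G_\lambda(\hat x,y),\qquad G_\lambda(x,y)\le e^{-\chi(x)+L^C}G_\lambda(\hat x,y)\ \text{ if }|x-y|\ge\ell.
\end{equation}
If $\chi(x)<\infty$, a self-avoiding optimal path for $\chi(x)$ meets $\cC$ at some $v\in B(x,\ell)$. Then $G_\lambda(x,v)\ge e^{-\chi(x)-L^C}$ and $G_\lambda(v,\hat x)\ge e^{-L^C}$, and \eqref{tri} gives the first bound.

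For the second, stop a path of positive weight from $x$ to $y$ at its first site $v\in\cC$. This initial piece stays in $B(x,L^2)$. Erase its loops. By \eqref{tri}, the initial pieces with a given loop erasure $\gamma$ have total weight at most $\prod_{z\in\gamma\setminus\{v\}}L/(1+\xi_-(z))$, omitting the factor at $v$. This is at most $e^{-\chi(x)+L^C}$, because by Lemma~\ref{typ}(iv) we can continue $\gamma$ from $v$ to distance $\ell$ from $x$ at cost $L^C$. There are at most $e^{L^C}$ choices of $\gamma$, and $G_\lambda(v,y)\le e^{L^C}G_\lambda(\hat x,y)$ by \eqref{tri}. This proves \eqref{entry}.

Applying \eqref{entry} at both ends gives (ii), except for the lower bound when $|x-y|<2\ell$. In that case use $G_\lambda\le L$ and $g_\lambda(x,y)\le L^C$.
\end{proof}

\begin{lemma}[Stability]\label{stab}
Fix $C'>0$. Let $\xi,\xi'\in\Omega_L$ differ at no more than $L^{C'}$ sites of $B(R)$, and let $g'_\lambda$ be the cost defined by $\xi'$. Then $|g_\lambda(0,x)-g'_\lambda(0,x)|\le L^C$ for $|x|\le R/L$, where $C$ depends on $C'$.
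\end{lemma}

\begin{proof}
Split the paths from $\hat0$ to $\hat x$ that leave $B(R/2)$ at their first exit. By Lemma~\ref{typ}(ii) they have total weight at most $e^{CL-c\kappa R}$, which is less than $\frac12e^{-g_\lambda(0,x)}$.

To the remaining paths apply \eqref{cut}, where $A$ is the set of sites in $B(R/2)$ at which the two reduced potentials differ. Then $|A|\le L^C$, and each loop factor is at most $L$. The weights that occur in $P(v,w)$ are the same for $\xi$ and $\xi'$. Remove the first and last step of such a path where necessary, and apply Lemma~\ref{cost} to $\xi'$. This gives $P(v,w)\le\exp\{L^C-g'_\lambda(v,w)\}$.

There are at most $e^{L^C}$ sequences in \eqref{cut}. Using the triangle inequality of Lemma~\ref{cost}(i) at most $|A|+2$ times, we get $g_\lambda(0,x)\ge g'_\lambda(0,x)-L^C$. The claim follows by symmetry.
\end{proof}

The next lemma replaces all regularity assumptions on the law of the potential.

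\begin{lemma}[Level sets are thin]\label{thin}
There is a constant $\delta>0$ such that, for $S/2\le r\le R/L$, $\sigma\ge\eps$ and $h\in\R$,
\[
\#\big\{x\in B(r)\colon|g_\lambda(0,x)-h|\le\sigma\kappa r\big\}\le C\sigma^\delta r^d.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma$ is small. It suffices to bound the set $F$ of those $x$ in the given set with $|x|\ge\sqrt\sigma\,r$.

Let $x\in F$, and let $\rho$ be an integer with $C_0\sigma r\le\rho\le\sqrt\sigma\,r/2$, where $C_0$ is a large constant. Note that $\rho$ exceeds any fixed power of $L$. A path from $\hat0$ to $\hat x$ first enters $B(x,\rho)$ along some edge $(v,w)$. Hence
\[
G_\lambda(\hat0,\hat x)\le\sum_{(v,w)}G_\lambda(\hat0,v)\,G_\lambda(w,\hat x).
\]
The sum has at most $e^{CL}$ terms. By Lemma~\ref{typ}(ii) and Lemma~\ref{cost}(ii), some $v$ with $|v-x|=\rho+1$ satisfies $g_\lambda(0,v)\le g_\lambda(0,x)-c\kappa\rho+L^C$. By Lemma~\ref{cost}(i) there is a constant $c_1>0$ such that
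\[
g_\lambda(0,z)\le g_\lambda(0,x)-\tfrac c2\kappa\rho+L^C<h-\sigma\kappa r\qquad\text{for all }z\in B(v,c_1\rho).
\]
So $B(v,c_1\rho)$ does not meet $F$.

Fix a large odd integer $N$, and consider the nested partitions of $\Z^d$ into cubes of side $N^i$. Suppose $16C_0\sigma r\le N^i\le\sqrt\sigma\,r$. We claim that each cube of side $N^i$ has a subcube of side $N^{i-1}$ that misses $F$. Either the central subcube does, or it contains some $x\in F$. In the latter case take $\rho=\lfloor N^i/8\rfloor$. Then $v$ lies in the cube, and the subcube containing $v$ lies in $B(v,c_1\rho)$.

There are at least $\frac12\log_N(1/\sigma)-C$ admissible values of $i$, and each of them removes a proportion $N^{-d}$ of the remaining volume. Hence $|F|\le C\sigma^\delta r^d$.
\end{proof}

\subsection{Return to the true potential}

\begin{lemma}[Comparison of Green's functions]\label{comp}
On $\Omega_L$, let $D\subset B(R)$ and $q\le\lambda\le e^{L+1}$, and suppose $\lambda\ge\lambda_1(D)+e^{-L}$. Then
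\[
G^D_\lambda(x,y)\le e^{CL^{9/4}}\,G_\lambda(x,y)^{1-\eps}\qquad\text{for }x,y\in D.
\]
\end{lemma}

\begin{proof}
Apply \eqref{cut} to $G_\lambda^D$ with $A=\{z\in D\colon\xi(z)\ne\xi^\circ(z)\}$. The loop factors are at most $e^L$. Since $\xi^\circ=0$ on $A$, we have $P(v,w)\le(2d+\lambda)^2G_\lambda(v,w)$.

Let $\Pi=\prod_{i=0}^kG_\lambda(z_i,z_{i+1})$ and $m=\lfloor L^{5/4}\rfloor$. By \eqref{tri}, $\Pi\le L^kG_\lambda(x,y)$. The $z_1,\dots,z_k$ are distinct bad sites, so no $m+1$ of them lie in a ball of radius $S$. Lemma~\ref{typ}(ii) therefore gives
\[
\Pi\le\exp\big\{CL(k+1)-cS\lfloor(k-1)_+/m\rfloor\big\}.
\]
Use the first bound for $\Pi^{1-\eps}$ and the second for $\Pi^\eps$. There are at most $e^{CLk}$ sequences of length $k$, so
\[
G^D_\lambda(x,y)\le G_\lambda(x,y)^{1-\eps}\sum_{k\ge0}\exp\big\{CL(k+1)-c\sqrt S\lfloor(k-1)_+/m\rfloor\big\}.
\]
The series is at most $e^{CLm}$.
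\end{proof}

Define the \emph{local growth rate}
\[
\zeta(x)=\inf_{t>0}\frac1t\log\E_x\big[e^{\int_0^t\xi(X_s)\dd s};\,X_s\in B(x,\ell)\text{ for all }s\le t\big].
\]
It is an increasing function of the potential in $B(x,\ell)$. By considering the walk that does not jump, and by letting $t\to0$ and $t\to\infty$, we get
\begin{equation}\label{zeta}
\xi(x)-2d\le\zeta(x)\le\min\{\xi(x),\lambda_1(B(x,\ell))\}.
\end{equation}
In particular, by \eqref{form}, $\zeta(x)>q$ is possible only if $B(x,\ell)$ contains a bad site. On $\Omega_L$ this forces $|x|\ge S/2$.

Taking for $x$ a maximiser of a nonnegative principal eigenfunction, we see that
\begin{equation}\label{small}
\lambda_1(A)\le\max_{x\in A}\zeta(x)\qquad\text{if $A$ has diameter at most $\ell$.}
\end{equation}
By the Markov property,
\begin{equation}\label{grow}
u(s,x)\,e^{(t-s)\zeta(x)}\le U(t)\qquad\text{for }s\le t.
\end{equation}

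Now let $q\le\lambda\le\zeta(x)$, and split the time integral in $e^{t\lambda}G_\lambda(0,x)$ at $t$. By \eqref{grow} and $\xi^\circ\le\xi$, the first part is at most $tU(t)$. For $s\ge t$ we have $e^{\lambda(t-s)}\le e^{q(t-s)}$, so the second part is at most $e^{tq}G_q(0,x)\le Le^{tq}$. Therefore
\begin{equation}\label{lower}
t\lambda+\log G_\lambda(0,x)\le\max\{\log U(t),tq\}+2L\qquad\text{for }t\le e^L.
\end{equation}

\begin{lemma}[Eigenvalues are local]\label{eig}
On $\Omega_L$, if $D\subset B(R)$ and $\xi\le e^L$ on $D$, then $\lambda_1(D)\le\max\{q,\max_D\zeta\}+e^{-L}$.
\end{lemma}

\begin{proof}
Suppose $\lambda=\lambda_1(D)>q$. Let $f\ge0$ be a principal eigenfunction, extended by zero, with maximum $f(z)=1$. Then $(\lambda-\Delta-\xi^\circ)f\le(\xi-\xi^\circ)f$, and the right side is supported on bad sites. Apply $G_\lambda$ and Lemma~\ref{typ}(ii). This gives $f(y)\le\exp\{CL-c\rho\}$ whenever $y$ has distance at least $\rho$ from all bad sites.

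The ball $B(z,\ell)$ contains at most $L^{5/4}$ bad sites. So there is an integer $k\in[1,\ell/2]$ such that the sphere $\{|y-z|=k\}$ has distance at least $L^{5/4}/10$ from all bad sites. Let $A=D\cap B(z,k-1)$. The function $f\mathbf 1_A$ has norm at least one, so its Rayleigh quotient is at least
\[
\lambda-\sum_{x\in A,\ y\notin A,\ x\sim y}f(x)f(y)\ge\lambda-e^{-L}.
\]
Now use \eqref{small}.
\end{proof}

For a power of two $r\in[S/2,R]$, define the quantile
\[
\zeta^*_r=\sup\{v\colon\Prob(\zeta(0)\ge v)\ge L^{4d+1}r^{-d}\}.
\]
Then $\Prob(\zeta(0)>\zeta^*_r)\le L^{4d+1}r^{-d}\le\Prob(\zeta(0)\ge\zeta_r^*)$.

\begin{lemma}[Accessible high sites]\label{rec}
Almost surely, for all large $L$ and all such $r$, there is $y\in B(r/L)$ with $\zeta(y)\ge\zeta_r^*$ and $\chi(y)\le L^{3d}$. If $r\ge e^{\sqrt L}$, then $\zeta^*_r\ge q+\eta/2$.
\end{lemma}

\begin{proof}
Both conditions on $y$ are increasing events, and the second has probability at least $c$ by Lemma~\ref{typ}(iv). By Harris' inequality they hold together with probability at least $cL^{4d+1}r^{-d}$. There are $c(r/(L\ell))^d$ disjoint balls of radius $\ell$ with centres in $B(r/L)$. So the probability that no such $y$ exists is at most $e^{-cL}$, and the Borel--Cantelli lemma applies.

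Let $k=j^{d+1}$. A cube of side $k$ on which $\xi\ge b$ has principal eigenvalue at least $b-d\pi^2/k^2\ge q+\eta/2$. By \eqref{small} and stationarity,
\[
\Prob(\zeta(0)\ge q+\eta/2)\ge k^{-d}e^{-jk^d}\ge\exp\{-CL^{3/8}\}.
\]
This proves the second claim.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}: Localisation}\label{sec3}

Section~\ref{sec31} decomposes $u$, states three propositions, and deduces the theorems from them. The propositions are proved in Sections~\ref{sec32}--\ref{sec34}.

\subsection{Decomposing $u$ by the best site visited}\label{sec31}
Let $n$ be a large integer and $t\in I_n=[e^{n-1},e^n]$. Put
\[
\Theta(L)=\big\langle(\xi(0)/\log\xi(0))^d;\ \xi(0)>e^L\big\rangle,\qquad L_n=\min\{L\ge10n\colon e^{dn}\Theta(L)\le n^2\}.
\]
By (A1), $L_n$ is finite, and it is nondecreasing in $n$. We use the objects of Section~\ref{sec2} for every $L\ge L_n$. Values other than $L=10n$ matter only for tails close to the limit allowed by (A1).

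For $L\ge L_n$, a site $x\in B(R)$ is an \emph{$L$-peak} if $\xi(x)\le e^L$ and $\zeta(x)>q$, and if in addition $\zeta(x)>e^{L-2}$ in the case $L>L_n$. For an $L$-peak $x$, put
\begin{gather*}
D_{L,x}=\{y\in B(R)\colon\xi(y)\le e^L,\ \zeta(y)\le\zeta(x)\},\\
u_{L,x}(t,y)=\E_0\big[e^{\int_0^t\xi(X_s)\dd s};\ X_t=y,\ \tau_x\le t,\ X_s\in D_{L,x}\text{ for all }s\le t\big].
\end{gather*}
The pair $(L,x)$ is \emph{relevant} at time $t$ if $\sum_yu_{L,x}(t,y)\ge e^{-L^2}U(t)$. Its \emph{island} is $B(x,\ell)$. We call it \emph{$K$-isolated} if $\xi\le\zeta(x)-K$ on $B(x,\ell)\setminus\{x\}$.

\begin{prop}[The mass lies on relevant islands]\label{p1}
Almost surely on $\cI$, the following hold uniformly in $t\in I_n$ as $n\to\infty$.
\begin{enumerate}
\item[(i)] We have $u(t,\cdot)\le u_0(t,\cdot)+\sum u_{L,x}(t,\cdot)$, where the sum is over the relevant pairs and $u_0(t,\cdot)\ge0$ has total mass $o(U(t))$.
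\item[(ii)] Every $L$-peak satisfies $\sum_{y\notin B(x,\ell)}u_{L,x}(t,y)\le e^{-c\ell}U(t)$. If it is $K$-isolated, then $\sum_{y\ne x}u_{L,x}(t,y)\le(C/K+e^{-c\ell})U(t)$.
\end{enumerate}
\end{prop}

\begin{prop}[Relevant peaks are nearly optimal]\label{p2}
There is a constant $C_1$ such that the following holds almost surely on $\cI$, for all large $n$. If $(L,x)$ is relevant at time $t\in I_n$, then there is a power of two $r$ such that, with $\kappa=\kappa(\zeta(x))$,
\begin{gather}
S/2\le|x|\le r\le C_1e^n\zeta(x)/\kappa,\qquad\zeta(x)>\zeta^*_r,\label{r1}\\
\big|t\zeta(x)-\chi(x)-g_{\zeta(x)}(0,x)-\log U(t)\big|\le C_1\eps\kappa r,\qquad\chi(x)\le C_1\kappa r.\label{r2}
\end{gather}
Moreover, $\zeta(x)\ge e^{L-2}$ if $L>10n$.
\end{prop}

\begin{prop}[Ties are rare]\label{p3}
Almost surely on $\cI$, for all large $n$, at most $L_n^C$ pairs are relevant at some time in $I_n$, and at no time in $I_n$ do three relevant pairs have pairwise disjoint islands. The conditional probability, given $\cI$, that two pairs with disjoint islands are relevant at time $t$ tends to zero as $t\to\infty$.
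\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm1}]
At time $t\in I_n$, choose by a fixed rule a maximal family of relevant pairs with disjoint islands. For large $n$ it has one or two members, and with high probability it has one. Let $\Za$ and $\Zb$ be their sites. If there is only one, let $\Zb$ be a neighbour of $\Za$. (For small $t$ the choice is arbitrary.) Every relevant island meets a chosen one.

Put $\varrho(x)=(\log|x|)^{3/\theta}$. A relevant pair has $|x|\ge S/2$, and so $L\le C(\log|x|)^{1/\theta}$. Hence, for large $n$,
\begin{equation}\label{meet}
\ell\le\varrho(x),\qquad\text{and}\qquad|x-x'|\le\varrho(x)\ \text{ if the islands of $(L,x)$ and $(L',x')$ meet.}
\end{equation}
By \eqref{tail} and the Borel--Cantelli lemma, almost surely for all large $|x|$, we have $\xi(x)\le|x|^2$, and $B(x,\varrho(x))$ contains at most one site with $\xi\ge|x|^{4/5}$.

Call a relevant pair \emph{near} if $|x|\le e^{30n}$, and \emph{far} otherwise. If $L>10n$, then $e^{L-2}\le\xi(x)\le|x|^2$. So near pairs have $L\le90n$.

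If $(L,x)$ is far, then \eqref{r1} shows that every relevant pair with site $x'\in B(x,\varrho(x))$ has $\xi(x')\ge\zeta(x')\ge|x|^{9/10}$. Thus $x'=x$, and $(L,x)$ is $e^n$-isolated. By \eqref{meet}, the site of a far pair is $\Za$ or $\Zb$. Similarly, the island of a near pair meets a chosen near island, and so lies within distance $3(90n)^{5/2}\le(\log t)^3$ of its centre.

A given site is an $L$-peak for at most three values of $L$, and $\sum_{L\ge L_n}|B(R)|e^{-c\ell}\to0$. Proposition~\ref{p1} now gives (i) and (ii).

Suppose that (iii) fails. Then at each time $t\ge e^{n_0}$ some ball of radius $(\log t)^3$ carries more than half of the mass. The functions $u(\cdot,z)$ and $U$ are continuous, by dominated convergence and (A1), so the same ball does this at all nearby times. Two sets that each carry more than half of the mass intersect. By compactness, a finite chain of intersecting balls leads from a fixed ball for time $e^{n_0}$ to a ball for time $e^n$.

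By (i), if $n_0$ is large, each ball used for a time in $I_k$ lies within distance $4k^3$ of the site of a pair relevant at that time. By Proposition~\ref{p3}, the chain therefore stays within distance $O(1)+\sum_{k\le n}Ck^3L_k^C\le L_n^C$ of the origin. But pairs relevant at a time in $I_n$ have $|x|\ge\exp\{cL_n^\theta\}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Fix $K>0$ and let $(L,x)$ be relevant. By \eqref{zeta}, \eqref{r1} and $L\le C(\log|x|)^{1/\theta}$,
\[
\exp\{-\varphi(\zeta(x)+2d)\}\le\Prob(\zeta(0)>\zeta^*_r)\le L^{4d+1}r^{-d}\le|x|^{-d+o(1)}.
\]
In particular, $\zeta(x)\to\infty$ as $n\to\infty$. By (A3) there is $\delta'>0$ such that $\varphi(\zeta(x)-K)\ge(\frac12+\delta')d\log|x|$ for large $n$. Thus $\zeta(x)-K\ge v_x$, where
\[
v_x=\inf\{v\colon\varphi(v)\ge(\tfrac12+\delta')d\log|x|\}
\]
is deterministic.

The probability that $B(x,\varrho(x))$ contains two sites with $\xi>v_x$ is at most $|x|^{-(1+2\delta')d+o(1)}$, which is summable over $x$. Since $\xi(x)\ge\zeta(x)>v_x$, almost surely for large $n$ every relevant pair satisfies $\xi\le\zeta(x)-K$ on $B(x,\varrho(x))\setminus\{x\}$.

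Hence all relevant pairs are $K$-isolated. Also, two of them with intersecting islands have the same site. Otherwise, by \eqref{meet}, each would have a smaller value of $\zeta$ than the other. So the site of every relevant pair is $\Za$ or $\Zb$, and with high probability it is $\Za$. By Proposition~\ref{p1}, the other sites carry a proportion at most $C/K+o(1)$ of the mass. Let $K\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{p1}: Estimating $u_{L,x}$ and the remainder}\label{sec32}
We work on $\cI$. We take $n$ so large that $\Omega_L$, \eqref{origin} and the conclusion of Lemma~\ref{rec} hold for all $L\ge10n$.

\begin{lemma}[Lower bound for the total mass]\label{low}
Almost surely on $\cI$, for large $n$, for $t\in I_n$ and $L=L_n$, we have $\log U(t)\ge tq+e^{L/20}$. If $L_n>10n$, then $\log U(t)\ge te^{L_n-2}$.
\end{lemma}

\begin{proof}
Suppose $L=L_n=10n$. Take $y$ from Lemma~\ref{rec} with $e^{\sqrt L}\le r<2e^{\sqrt L}$, and let $\lambda=q+\eta/2$. Lemma~\ref{cost} gives $-\log G_\lambda(0,y)\le e^{2\sqrt L}$. Since $t\ge e^{L/10-1}$, \eqref{lower} yields $\log U(t)\ge tq+t\eta/4$, which suffices.

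Suppose $L_n>10n$, so that $e^{dn}\Theta(L_n-1)>n^2$. For a small constant $c_2>0$, consider the sites $x\in\cC$ with
\[
\xi(x)>e^{L_n-1},\qquad|x|\le c_2e^n\xi(x)/\log\xi(x).
\]
If $d\ge2$, condition on the set $\{\xi\ge-M\}$. The values of $\xi$ on $\cC$ remain i.i.d., and by the ergodic theorem $|\cC\cap B(\rho)|\ge c\rho^d$ for large $\rho$. So the number of such sites is a sum of independent indicators with mean at least $cn^2$. For $d=1$ this holds without conditioning. By the Borel--Cantelli lemma such a site $x$ exists for all large $n$ with $L_n>10n$.

Now use the scale $L=\lceil\log\xi(x)\rceil\ge L_n$ and $\lambda=\xi(x)-2d$. If $c_2$ is small, Lemma~\ref{cost} gives $-\log G_\lambda(0,x)\le t\xi(x)/4$. Since $q\le Ce^{2j}$, \eqref{lower} gives $\log U(t)\ge t\xi(x)/2\ge te^{L_n-2}$. This implies both claims.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
(i) The \emph{class} of a trajectory $(X_s)_{s\le t}$ is the least $L\ge L_n$ such that $\xi\le e^L$ along it. The number of jumps is Poisson with mean $2dt$. So trajectories of class $L$ that leave $B(R)$ contribute at most $e^{te^L}(2det/R)^R\le e^{-R}$ to $U(t)$.

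For any other trajectory of class $L$, let $x$ be a visited site with the largest value of $\zeta$. If $x$ is an $L$-peak, the trajectory is counted in $u_{L,x}$. By \eqref{zeta}, this is always the case when $L>L_n$.

The remaining trajectories have class $L=L_n$ and stay in $\{y\in B(R)\colon\xi(y)\le e^L,\ \zeta(y)\le q\}$. By Lemma~\ref{eig} they contribute at most $|B(R)|e^{tq+1}$, which is $o(U(t))$ by Lemma~\ref{low}. Finally, the pairs that are not relevant contribute at most $\sum_{L\ge L_n}|B(R)|e^{-L^2}U(t)=o(U(t))$.

(ii) Put $D=D_{L,x}$ and $\mu=\zeta(x)+2e^{-L}$. By Lemma~\ref{eig}, Lemma~\ref{comp} applies to $G^D_\mu$. Since $\xi(x)\ge\zeta(x)$, we have $G^D_\mu(x,x)\ge1/(2d+1)$. Let
\[
v(y)=\frac{G^D_\mu(y,x)}{G^D_\mu(x,x)}=\E_y\big[e^{\int_0^{\tau_x}(\xi(X_s)-\mu)\dd s};\ \tau_x<\tau_{D^c}\big].
\]
By Lemmas~\ref{comp} and~\ref{typ}(ii),
\begin{equation}\label{vdec}
v(y)\le\exp\{CL^{9/4}-c|x-y|\}.
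\end{equation}
Let $p_s$ be the Dirichlet kernel of $e^{s(\Delta+\xi)}$ in $D$. Reversing time and stopping at $\tau_x$ gives
\[
u_{L,x}(t,y)\le e^{t\mu}\,v(y)\,\sup_{s\le t}e^{-s\mu}p_s(0,x).
\]
By \eqref{grow}, the supremum is at most $e^{-t\zeta(x)}U(t)$. It is also at most $(2d+1)G^D_\mu(0,x)$, because $G^D_\mu(0,x)\ge e^{-s\mu}p_s(0,x)G^D_\mu(x,x)$. As $t\le e^L$, we conclude that
\begin{equation}\label{key}
u_{L,x}(t,y)\le C\,v(y)\,\min\big\{U(t),\ e^{t\zeta(x)}G^D_\mu(0,x)\big\}.
\end{equation}
Together with \eqref{vdec} and $\ell=L^{5/2}$, this proves the first claim.

If $(L,x)$ is $K$-isolated, then $(2d+K)v(y)\le\sum_{z\sim y}v(z)$ for $y\in B(x,\ell)\setminus\{x\}$. Sum over these $y$, and use $v(x)=1$ and $\sum_{z\notin B(x,\ell)}v(z)\le1$. This gives $\sum_{y\in B(x,\ell)\setminus\{x\}}v(y)\le4d/K$, and the second claim follows from \eqref{key}.
\end{proof}

\subsection{Proof of Proposition~\ref{p2}: Comparing a peak with the total mass}\label{sec33}
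Let $(L,x)$ be relevant at time $t$. Write $\zeta=\zeta(x)$, $\kappa=\kappa(\zeta)$ and $\Gamma=-\log G_\zeta(0,x)$. Since $\zeta>q$, we have $|x|\ge S/2$. So Lemma~\ref{typ}(ii) gives $\Gamma\ge c_3\kappa|x|$ for a constant $c_3>0$, and $\eps\Gamma$ exceeds any fixed power of $L$.

Sum \eqref{key} over $y$, and use \eqref{vdec}, Lemma~\ref{comp} and $G_\mu\le G_\zeta$. By the definition of relevance and Lemma~\ref{low},
\begin{equation}\label{up}
0\le\log U(t)\le t\zeta-\Gamma+2\eps\Gamma.
\end{equation}
In particular, $\Gamma\le2t\zeta$ and $\log U(t)\le t\zeta$. The last assertion of the proposition follows, from Lemma~\ref{low} if $L=L_n$, and from the definition of a peak otherwise.

Next we show that
\begin{equation}\label{tq}
tq\le\log U(t)+3\eps\Gamma.
\end{equation}
For $L=L_n$ this follows from Lemma~\ref{low}. For $L>L_n$ we have $q\le\eps\zeta$. If then $tq>\log U(t)$, \eqref{lower} gives $t\zeta\le\Gamma+tq+2L$. Hence $t\zeta\le3\Gamma$ and $tq\le3\eps\Gamma$.

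Combining \eqref{lower}, \eqref{up} and \eqref{tq}, we obtain
\[
|t\zeta-\Gamma-\log U(t)|\le4\eps\Gamma.
\]
Let $r$ be the least power of two with $\Gamma\le c_3\kappa r$. Then $|x|\le r\le4t\zeta/(c_3\kappa)$. By Lemma~\ref{cost}(ii) and \eqref{origin}, $\Gamma=\chi(x)+g_\zeta(0,x)+O(L^C)$. This proves \eqref{r2} and the first part of \eqref{r1}.

Finally, suppose that $\zeta\le\zeta^*_r$, and take $y\in B(r/L)$ from Lemma~\ref{rec}. Then $\zeta(y)\ge\zeta$, and Lemma~\ref{cost} gives $-\log G_\zeta(0,y)\le C\kappa r/L+L^C\le\Gamma/2$. Apply \eqref{lower} at $y$, followed by \eqref{tq} and \eqref{up}. This gives
\[
t\zeta-\Gamma/2\le\log U(t)+4\eps\Gamma\le t\zeta-\Gamma+6\eps\Gamma,
\]
which is impossible. Hence $\zeta>\zeta^*_r$. \qed

\subsection{Proof of Proposition~\ref{p3}: Resampling the islands}\label{sec34}
Fix $n$. For $L\ge L_n$ and a power of two $r$ with $S/2\le r\le C_1e^{n+L}/L$, put
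\[
J(L,r)=\begin{cases}(\max\{q,\zeta^*_r\},\,e^L]&\text{if }L\le L_n+1,\\(e^{L-2},\,e^L]&\text{if }L\ge L_n+2.\end{cases}
\]
Note that $r\le R/L$. Call $(L,r,x)$ a \emph{candidate} if $S/2\le|x|\le r$ and $\zeta(x)\in J(L,r)$. By Proposition~\ref{p2}, each pair that is relevant at a time in $I_n$ gives a candidate. We have
\begin{equation}\label{count}
\Sigma_n:=\sum_{L,r}r^d\,\Prob(\zeta(0)\in J(L,r))\le CL_n^{4d+2}.
\end{equation}
Indeed, for $L\le L_n+1$ there are $O(L)$ terms, each at most $L^{4d+1}$. The other terms add up to at most
\[
Ce^{dn}\sum_{L\ge L_n+2}(e^L/L)^d\,\Prob(\xi(0)>e^{L-2})\le Ce^{dn}\Theta(L_n)\le Cn^2.
\]
By Markov's inequality and the Borel--Cantelli lemma, there are at most $L_n^{4d+4}$ candidates for all large $n$. This is the first assertion.

Let $\bar\eps$ be the value of $\eps$ for $L=L_n$, so that $\eps\le\bar\eps$ for all $L\ge L_n$. Let $k\in\{2,3\}$ and consider candidates $(L^i,r_i,x_i)$, $i\le k$. Using the scale $L^i$ for the $i$th one, write
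\[
\zeta_i=\zeta(x_i),\qquad\chi_i=\chi(x_i),\qquad w_i=\kappa(\zeta_i)r_i,\qquad f_i=\chi_i+g_{\zeta_i}(0,x_i).
\]
We say that they \emph{tie at time $t$} if their islands are pairwise disjoint, $\xi\in\bigcap_i\Omega_{L^i}$, and there is $h\in\R$ with
\begin{equation}\label{tie}
|t\zeta_i-f_i-h|\le C_1\bar\eps w_i,\qquad\chi_i\le C_1w_i,\qquad i\le k.
\end{equation}
Let $T_2$ be the event that some two candidates tie at a given time $t$. Let $T_3$ be the event that some three candidates tie at some time. By \eqref{r2} and the Borel--Cantelli lemma, it remains to prove
\begin{equation}\label{goal}
\Prob(T_k)\le\exp\{-cn^\theta\},\qquad k=2,3.
\end{equation}

\emph{Step 1: Resampling.} Fix triples $(L^i,r_i,x_i)$ in the above ranges, with disjoint islands. Obtain $\xi'$ from $\xi$ by resampling the potential independently on these islands. Then $\xi'$ has the law of $\xi$. The \emph{marks} $(\zeta_i,\chi_i)$, still computed from $\xi$, are independent of each other and of $\xi'$. Their laws do not depend on the $x_i$.

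Consider one of the scales $L=L^i$. An island of scale $L'$ has distance at least $\exp\{c(L')^\theta\}$ from the origin. So it meets $B(e^{3L})$ only if $L'\le CL^{1/\theta}$, and Lemma~\ref{stab} applies at scale $L$. Suppose now that the candidates tie and that $\xi'\in\bigcap_i\Omega_{L^i}$. Then \eqref{tie} still holds, with $2C_1$ in place of $C_1$, when each $f_i$ is replaced by
\[
f_i'(x_i)=\chi_i+g'_{\zeta_i}(0,x_i).
\]
Call this condition $(\ast)$. It depends only on $\xi'$, the marks and the positions $x_i$.

The joint law of $\xi'$ and the marks is the same for all positions. We may therefore sum over the positions under a single expectation:
\begin{equation}\label{union}
\Prob(T_k)\le C\,\Sigma_n^k\sum_{L\ge L_n}\Prob(\Omega_L^c)+\sum_{(L^i,r_i)_{i\le k}}\Big\langle\mathcal N\prod_{i\le k}\mathbf 1\{\zeta_i\in J(L^i,r_i)\}\Big\rangle.
\end{equation}
Here the expectation is over $\xi'$ and independent marks. The variable $\mathcal N$ is the number of $(x_1,\dots,x_k)\in\prod_iB(r_i)$ satisfying $(\ast)$ if $\xi'\in\bigcap_i\Omega_{L^i}$, and zero otherwise.

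\emph{Step 2: Counting positions.} We claim that
\begin{equation}\label{N}
\mathcal N\le C\bar\eps^{\,\delta/2}\prod_{i\le k}r_i^d.
\end{equation}
Fix $\xi'$ and the marks, and label the indices so that $w_1\ge\dots\ge w_k$. Under $(\ast)$ we have $|f'_i|\le Cw_i$ by Lemma~\ref{cost}(i), and
\begin{equation}\label{diff}
t(\zeta_i-\zeta_{i+1})=f'_i-f'_{i+1}+O(\bar\eps w_i),\qquad i<k.
\end{equation}
If $k=2$, then $t$ is given. For each $x_2$, \eqref{diff} confines $g'_{\zeta_1}(0,x_1)$ to an interval of length $C\bar\eps w_1$. So \eqref{N} follows from Lemma~\ref{thin}.

Let $k=3$. By Lemma~\ref{thin}, applied to $x_2$ for fixed $x_3$, the number of triples with $|f'_2-f'_3|\le\sqrt{\bar\eps}\,w_2$ obeys the bound \eqref{N}. For all other triples satisfying $(\ast)$, \eqref{diff} shows that $\zeta_2\ne\zeta_3$ and
\[
t_*:=\frac{f'_2-f'_3}{\zeta_2-\zeta_3}=t\,\big(1+O(\sqrt{\bar\eps})\big).
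\]
Since $t|\zeta_1-\zeta_2|\le Cw_1$ by \eqref{diff}, we obtain
\[
f'_1(x_1)=f'_2(x_2)+t_*(\zeta_1-\zeta_2)+O(\sqrt{\bar\eps}\,w_1).
\]
The first two terms on the right depend on neither $t$ nor $x_1$. Applying Lemma~\ref{thin} to $x_1$, for fixed $x_2$ and $x_3$, proves \eqref{N}.

By \eqref{count}, \eqref{union}, \eqref{N} and Lemma~\ref{typ},
\[
\Prob(T_k)\le C\,\Sigma_n^k\Big(\sum_{L\ge L_n}e^{-cL^\theta}+\bar\eps^{\,\delta/2}\Big)\le L_n^C\exp\{-cL_n^\theta\}.
\]
Since $L_n\ge10n$, this gives \eqref{goal}. \qed

\begin{thebibliography}{KLMS09}
\bibitem[AP96]{AP96} P.~Antal and A.~Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24 (1996), 1036--1048.
\bibitem[BK01]{BK01} M.~Biskup and W.~K\"onig. Screening effect due to heavy lower tails in one-dimensional parabolic Anderson model. \emph{J. Stat. Phys.} 102 (2001), 1253--1270.
\bibitem[BKS18]{BKS18} M.~Biskup, W.~K\"onig and R.~S.~dos Santos. Mass concentration and aging in the parabolic Anderson model with doubly-exponential tails. \emph{Probab. Theory Related Fields} 171 (2018), 251--331.
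\bibitem[CM98]{CM98} T.~H.~Colding and W.~P.~Minicozzi II. Liouville theorems for harmonic sections and applications. \emph{Comm. Pure Appl. Math.} 51 (1998), 113--138.
\bibitem[DX19]{DX19} J.~Ding and C.~Xu. Poly-logarithmic localization for random walks among random obstacles. \emph{Ann. Probab.} 47 (2019), 2011--2048.
\bibitem[DX20]{DX20} J.~Ding and C.~Xu. Localization for random walks among random obstacles in a single Euclidean ball. \emph{Comm. Math. Phys.} 375 (2020), 949--1001.
\bibitem[FM14]{FM14} A.~Fiodorov and S.~Muirhead. Complete localisation and exponential shape of the parabolic Anderson model with Weibull potential field. \emph{Electron. J. Probab.} 19 (2014), no.~58.
\bibitem[GKM07]{GKM07} J.~G\"artner, W.~K\"onig and S.~Molchanov. Geometric characterization of intermittency in the parabolic Anderson model. \emph{Ann. Probab.} 35 (2007), 439--499.
\bibitem[GM90]{GM90} J.~G\"artner and S.~Molchanov. Parabolic problems for the Anderson model I. \emph{Comm. Math. Phys.} 132 (1990), 613--655.
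\bibitem[HKM06]{HKM06} R.~van der Hofstad, W.~K\"onig and P.~M\"orters. The universality classes in the parabolic Anderson model. \emph{Comm. Math. Phys.} 267 (2006), 307--353.
\bibitem[K16]{K16} W.~K\"onig. \emph{The Parabolic Anderson Model}. Birkh\"auser, 2016.
\bibitem[KLMS09]{KLMS09} W.~K\"onig, H.~Lacoin, P.~M\"orters and N.~Sidorova. A two cities theorem for the parabolic Anderson model. \emph{Ann. Probab.} 37 (2009), 347--392.
\bibitem[KMS06]{KMS06} W.~K\"onig, P.~M\"orters and N.~Sidorova. Complete localisation in the parabolic Anderson model with Pareto-distributed potential. arXiv:math/0608544 (2006).
\bibitem[LM12]{LM12} H.~Lacoin and P.~M\"orters. A scaling limit theorem for the parabolic Anderson model with exponential potential. In \emph{Probability in Complex Physical Systems}, Springer, 2012.
\bibitem[LSS97]{LSS97} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997), 71--95.
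\bibitem[PP96]{PP96} M.~D.~Penrose and A.~Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.} 28 (1996), 29--52.
\bibitem[Si26]{S26} N.~Sidorova. Full asymptotics for the parabolic Anderson model with Pareto potential in the heaviest-tailed regime. arXiv:2609.39663 (2026).
\bibitem[ST14]{ST14} N.~Sidorova and A.~Twarowski. Localisation and ageing in the parabolic Anderson model with Weibull potential. \emph{Ann. Appl. Probab.} 24 (2014), 2091--2119.
\bibitem[Sz98]{S98} A.-S.~Sznitman. \emph{Brownian Motion, Obstacles and Random Media}. Springer, 1998.
\bibitem[T07]{T07} R.~Tessera. Volume of spheres in doubling metric measured spaces and in groups of polynomial growth. \emph{Bull. Soc. Math. France} 135 (2007), 47--64.
\end{thebibliography}

\end{document}
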